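\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\title[Analytic torsion of stratified pseudomanifolds]{A Bismut--Zhang theorem for stratified pseudomanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\dep}{\mathsf{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\nm}{\|\cdot\|}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
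\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\LIM}{LIM}

\begin{document}

\begin{abstract}
We compute the analytic torsion of a compact stratified pseudomanifold with an iterated wedge metric and an arbitrary flat bundle on its regular part. The depth and the dimensions of the strata are arbitrary, and the geometry of the links may vary. No Witt, acyclicity, spectral gap or unimodularity condition is imposed. The logarithm of the ratio of the Ray--Singer and Milnor metrics on the determinant of intersection cohomology is a sum of Mathai--Quillen integrals over the normal cycles of the strata. In the unimodular case, a closed stratum contributes the integral of its Euler form against an explicit spectral invariant of the link.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Ray and Singer \cite{RS} defined analytic torsion in the hope of recovering Reidemeister torsion from the spectrum of the Laplace operator. For closed manifolds this was confirmed by Cheeger \cite{Che1} and M\"uller \cite{Mul}. The general form of the theorem is due to Bismut and Zhang \cite{BZ}: for every flat bundle, the logarithms of the two torsions differ by the integral of an explicit current. The effect of a boundary was determined by L\"uck \cite{Luc} and by Br\"uning and Ma \cite{BM}. On a space with iterated conical singularities, Cheeger's Hodge theory \cite{Che3,Che2} computes intersection cohomology \cite{GM}, and Dar \cite{Dar} asked for the corresponding comparison of torsions.

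The first evidence came from cones. Hartmann and Spreafico \cite{HS1} showed that the torsion of the cone over an odd dimensional manifold $W$ has three factors: the square root of the torsion of $W$, a factor involving Betti numbers, and the boundary term of \cite{BM}. When $W$ has even dimension a further spectral invariant appears \cite{Ver,MuV}. Isolated conical singularities were later settled by Ludwig \cite{Lud1,Lud2} and by Hartmann and Spreafico \cite{HS2}.

Less is known for a singular stratum $Y$ of positive dimension. In depth one, Mazzeo and Vertman \cite{MV} proved independence of the metric when $Y$ and the whole space are odd dimensional. In that parity there are two comparison theorems. The one of Albin, Rochon and Sher \cite{ARS} requires acyclic links and a spectral gap, and the one of Hartmann and Vertman \cite{HV} requires the underlying space to be a manifold. For even dimensional $Y$, the method of \cite{ARS} produces an extra term, which is left uncomputed there. In higher depth, trace asymptotics are available under Witt conditions \cite{AG,HLV}. In this paper we prove the comparison theorem, with all its local terms, in any depth, for strata of any dimension, and for any flat bundle.

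We need some notation; precise definitions are in Section \ref{s3}. Let $X$ be a compact stratified pseudomanifold, not necessarily orientable, and let $F$ be a flat real vector bundle on its regular part $X_{\rm reg}$. Let $G=(g,h)$ consist of an admissible wedge metric $g$ and a metric $h$ on $F$. Near a stratum $Y$ with link $L$ we have, to leading order,
\[
g=g_Y+dr^2+r^2g_{L,y},\qquad y\in Y .
\]
Admissibility means that $g_Y$ has no correction of first order in $r$. The rigid metrics of \cite{ALMP}, which exist on every $X$, and the exact wedge metrics of \cite{ARS} are admissible.

Throughout, $d$ is either always the maximal or always the minimal closed extension of the exterior derivative. Its cohomology $H(X)$ is the intersection cohomology of $F$ for the upper or the lower middle perversity, respectively. With $\Delta=(d+d^\dagger)^2$, the torsion zeta function, the analytic torsion, and the Ray--Singer metric on $\lambda(X)=\det H(X)$ are
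\begin{equation}\label{defT}
\mathsf t(s)=\frac12\sum_q(-1)^qq\,\zeta(s,\Delta^{(q)}),\qquad
\log T(X)=\mathsf t'(0),\qquad
\nm^{\rm RS}_X=T(X)^{-1}|\cdot|_{L^2}.
\end{equation}
The regularity of $\mathsf t$ at $0$ is part of Theorem \ref{t1}. To each stratum $Y$, the regular ones included, we attach three objects.

\emph{The link metric.} The local cohomology groups $\HH^q_y$, $y\in Y$, form flat bundles $\HH_Y^q$, with determinant line bundle $\lambda_Y$. If the link $L$ at $y$ has dimension $m$, then
\begin{equation}\label{stalk}
\HH^q_y=H^q(L)\quad\text{for } q\leq m/2\ \text{(maximal case)},\quad\text{for } q<m/2\ \text{(minimal case)},
\end{equation}
and $\HH_y^q=0$ otherwise. Let $\Sigma L$ be the suspension of $L$, with metric $dr^2+\sin^2r\,g_{L,y}$. The exact sequence of its two poles gives
\begin{equation}\label{poles}
\lambda_y^{\otimes2}\cong\lambda(\Sigma L)\otimes\lambda(L).
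\end{equation}
The link metric $|\cdot|_y$ on $\lambda_y$ is the square root of $\nm^{\rm RS}_{\Sigma L}\otimes\nm_L^{\rm RS}$. On $X_{\rm reg}$ we use instead the metric induced by $h$ on $\lambda_y=\det F_y$. We put $\theta_Y=d\log|\sigma|_y^2$, where $\sigma\neq0$ is any local flat section of $\lambda_Y$.

\emph{The normal cycle.} The stratum $Y$ is the interior of a compact manifold with corners $\wt Y$, over which $TY$ extends as a Euclidean bundle $E_Y$ with connection. Let $\U_Y$ be the Gaussian Thom form of $E_Y$. The normal cycle $\wh Y\subset E_Y$ consists of the pairs $(x,v)$ where $v$ is a nonnegative combination of the inward normals to the boundary faces through $x$. Thus $v=0$ over the interior.

\emph{A Morse function.} Let $\rho_Y$ be a total boundary defining function of $\wt Y$ that is positive and Morse on $Y$. Put $\Phi_Y(t,x,v)=(x,v+t\nabla\rho_Y(x))$. Filtering $X$ by strata, and each stratum by sublevel sets, gives
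\[
\lambda(X)\cong\bigotimes_Y\ \bigotimes_{d\rho_Y(x)=0}\lambda_x^{(-1)^{\ind x}}.
\]
The Milnor metric $\nm^{\rm M}_X$ is the one induced by the metrics $|\cdot|_x$.

\begin{theo}\label{t1}
For every compact stratified pseudomanifold $X$, every flat bundle $F$ on $X_{\rm reg}$, and all admissible data $G$, the function $\mathsf t(s)$ is regular at $s=0$, and
\[
\log\left(\frac{\nm_X^{\rm RS}}{\nm_X^{\rm M}}\right)^2=-\sum_Y\int_{[0,\infty)\times\wh Y}\Phi_Y^*(\theta_Y\wedge\U_Y).
\]
\end{theo}

For a closed manifold this is the theorem of Bismut and Zhang. It also determines the dependence of the torsion on the metric.

\begin{corol}\label{c1}
Let $G_u$, $0\leq u\leq1$, be a smooth path of admissible data, and let $\bar\theta_Y$, $\bar\U_Y$ be the corresponding forms over $[0,1]\times\wt Y$. Then
\[
\log\left(\frac{\nm^{\rm RS}_{X,G_1}}{\nm^{\rm RS}_{X,G_0}}\right)^2=\sum_Y\int_{[0,1]\times\wh Y}\bar\theta_Y\wedge\bar\U_Y .
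\]
\end{corol}

The link metric is given explicitly by the spectral data of the link.

\begin{theo}\label{t2}
Let $L$ be the link at $y$, of dimension $m$, and let $\nu_{q,i}$ be the eigenvalues of its Laplace operator on coexact $q$-forms. Put $b_q=\dim H^q(L)$, $p_q=|m-2q|$, $\alpha_q=\frac12(1+2q-m)$ and $\mu^\pm_{q,i}=(\nu_{q,i}+\alpha_q^2)^{1/2}\pm\alpha_q$. Then
\[
\Xi_L(s)=\sum_q(-1)^q\sum_i\sum_{j\geq0}\Big[\big((\mu^+_{q,i}+j)(\mu^-_{q,i}+j+1)\big)^{-s}-\big((\mu^-_{q,i}+j)(\mu^+_{q,i}+j+1)\big)^{-s}\Big]
\]
has a meromorphic continuation that is regular at $s=0$, and
\[
\log|\cdot|_y^2=\log|\cdot|^2_{L^2(L)}-\log T(L)+\frac12\sum_q(-1)^qb_q\log\frac{2^{p_q-1}\Gamma\big(\frac{p_q+1}{2}\big)^2}{\pi}+\frac12\,\Xi_L'(0).
\]
\end{theo}

If $L$ is an oriented manifold of odd dimension and $h$ is flat, the last two terms vanish by Hodge duality. Then $|\cdot|_y=T(L)^{-1/2}|\cdot|_{L^2}$, which is the square root found in \cite{HS1}.

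Suppose now that each $\lambda_Y$ has a flat metric $\mathsf m_Y$. This holds, for instance, when $F$ is the restriction of a unimodular flat bundle on $X$. A smooth triangulation of $(\wt Y,\partial\wt Y)$ and the metric $\mathsf m_Y$ define the classical Reidemeister metric of this pair with coefficients in $\HH_Y$. We call the product of these metrics the \emph{intersection Reidemeister metric} $\nm_X^{\rm R}$ on $\lambda(X)$. This definition replaces the choice of bases of intersection chains made in \cite{Dar}, a delicate point discussed in \cite{HS2}, and it applies to bundles that do not extend over the singular set.

\begin{theo}\label{t3}
In this situation put $c_Y(y)=\log(|\cdot|_y/\mathsf m_Y)^2$. Then
\[
\log\left(\frac{\nm_X^{\rm RS}}{\nm_X^{\rm R}}\right)^2=\sum_Y\int_{\wh Y}c_Y\,\U_Y .
\]
\end{theo}

The image of $\U_Y|_{\wh Y}$ on $\wt Y$ is the Gauss--Bonnet measure of the open stratum, in the manner of \cite{AW}. Its total mass is $\chi(\wt Y,\partial\wt Y)$, and for closed $Y$ it is the Euler form $e(TY)$. For example, let $X$ have one singular stratum $Y$ with acyclic links $L_y$, as in \cite{ARS}, and let $h$ induce a flat metric on $\det F$. Then $\nm^{\rm R}_X$ is the Reidemeister metric of the resolution of $X$ relative to its boundary, and the right hand side is
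\[
\int_Y\Big(\tfrac12\,\Xi'_{L_y}(0)-\log T(L_y)\Big)\,e(TY).
\]
This vanishes for odd dimensional $Y$, and it is the missing term for even dimensional $Y$. With integral coefficients the theorem takes the following form.

\begin{corol}\label{c2}
Let $F=F_\Z\otimes\R$ for a local system of lattices $F_\Z$ on $X_{\rm reg}$. Let $\mathsf m_Y$ give norm one to a generator of the determinant over $\Z$ of the local intersection cohomology of $F_\Z$. Let $R_q$ be the covolume of $IH^q(X;F_\Z)$ in the harmonic $q$-forms. Then
\[
\log T(X)=\sum_q(-1)^q\log\frac{R_q}{|IH^q(X;F_\Z)_{\rm tors}|}-\frac12\sum_Y\int_{\wh Y}c_Y\,\U_Y .
\]
\end{corol}

The proof is an induction on the depth that starts from \cite{BZ}. Section \ref{s4} obtains the heat trace expansion from locality and scaling, following ideas of \cite{Che2,BS}. Sections \ref{s5} and \ref{s6} study the difference of the two sides of Theorem \ref{t1}. The gluing formula there uses the transmission conditions of Vishik \cite{Vis}, as does Lesch \cite{Les}, but the cut may cross the singular set. Section \ref{s7} shows that the difference does not depend on the metric, by extending Gilkey's count of indices \cite{Gil} to invariants that are nonlocal along the link. Section \ref{s8} concludes by cutting and pasting, in the spirit of \cite{KKNO,LST}. The topological fact that the determinant of the cohomology of a constructible sheaf localizes on its characteristic cycle is due to Beilinson \cite{Beil}.

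We end with a remark on admissibility. A correction of first order in $r$ to $g_Y$ plays the role of a second fundamental form. For a boundary it produces the additional anomaly of \cite{BM}. Such metrics are not treated here.

\section{Preliminaries and notation}

\subsection{Determinant lines and Hilbert complexes}

For a graded vector space put $\det V=\bigotimes_q(\Lambda^{\rm top}V^q)^{(-1)^q}$. A finite filtration of a complex, whose graded pieces have finite dimensional cohomology, identifies the determinant of its cohomology with the product of those of the pieces. These identifications are compatible with refinement of filtrations \cite{KM}. They are canonical up to sign, and signs do not affect metrics.

We call a Hilbert complex \cite{BL} \emph{summable} if its Laplace operator $\Delta$ has discrete spectrum with polynomially bounded counting function. Let $\Pi$ be the projection on $\ker\Delta$, let $N$ be the degree operator, and let $\Str=\Tr(-1)^N$. Let $K=d^\dagger\Delta^{-1}(1-\Pi)$, so that $dK+Kd=1-\Pi$. For $t>0$ define a metric on the determinant of the cohomology by
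\begin{equation}\label{trunc}
\log\nm_t^2=\log|\cdot|^2_{L^2}-\int_t^\infty\Str\big(N\e^{-\tau\Delta}(1-\Pi)\big)\frac{d\tau}{\tau}.
\end{equation}

\begin{lem}\label{smooth}
Give a summable complex the inner products $\langle A_u\cdot,\cdot\rangle$, where $A_u$ is positive, invertible, of degree zero, and norm smooth in a parameter $u$ ranging in a compact set. Then the complexes are uniformly summable. The operator $\e^{-t\Delta_u}$ is smooth in $(t,u)$ in trace norm, and as $t\to0$ each of its derivatives is $O(t^{-c})$ for some $c$. Moreover,
\begin{equation}\label{var}
\partial_u\log\nm_t^2=\Str(B\e^{-t\Delta_u}),\qquad B=A_u^{-1}\partial_uA_u .
\end{equation}
\end{lem}

\begin{proof}
The projections $P_u$ on $\ker d$ and $Q_u$ on the range of $d$, orthogonal for $A_u$, are norm smooth. For instance $P_u=(PA_uP)^{-1}PA_u$. So $\Pi_u=P_u-Q_u$ and $K_u=(1-P_u)KQ_u$ are smooth in some Schatten class $S_p$, with $p$ an integer. With $\Gamma_u=K_uK_u^\dagger+K_u^\dagger K_u$, the same holds for
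\[
R_u=(1+\Delta_u)^{-1}=\Pi_u+\Gamma_u(1+\Gamma_u)^{-1}.
\]
Write $\e^{-t\Delta_u}$ as $R_u^p$ times the Cauchy integral of $\e^{-tz}(1+z)^p(z-\Delta_u)^{-1}$ along $|\arg(z+\frac12)|=\pi/4$. On this contour $(\Delta_u-z)^{-1}=R_u(1-(1+z)R_u)^{-1}$ has $u$-derivatives of polynomial growth in $z$. This proves the smoothness and the bounds.

Formula \eqref{var} is the computation of \cite{RS}. It suffices to check it for affine families, for which the eigenvalues and eigenvectors can be chosen analytic. If $\omega$ is a unit coexact eigenvector with eigenvalue $\nu$, differentiating the weak eigenvalue equation gives $\partial_u\nu=\langle Bd\omega,d\omega\rangle-\nu\langle B\omega,\omega\rangle$. Hence $\partial_u\Str(N\e^{-\tau\Delta})=\tau\partial_\tau\Str(B\e^{-\tau\Delta})$. Since also $\partial_u\log|\cdot|^2_{L^2}=\Str(B\Pi)$, the formula follows.
\end{proof}

We call a function of $t\in(0,1]$ \emph{classical} if it has an expansion $\sum_{j\geq j_0}\sum_{0\le l\leq l_0}a_{jl}t^{j/2}\log^lt$ as $t\to0$. When there are parameters, we require the expansion to be locally uniform in them, together with all parameter derivatives. The terms with $j=0$ form the \emph{order zero part}. We regard it as a polynomial in $\ell=\log t+\gamma$, where $\gamma$ is Euler's constant, and we write $\LIM$ for its value at $\ell=0$.

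Suppose that $\Str(N\e^{-t\Delta})$ is classical and that its order zero part is constant. The Mellin transform then shows that $\mathsf t(s)$ is regular at $0$ and that
\begin{equation}\label{lim}
\log(\nm^{\rm RS})^2=\LIM\log\nm_t^2 .
\end{equation}
Until the logarithms are excluded in Section \ref{s7}, we take \eqref{lim} as the definition of the Ray--Singer metric.

\subsection{The Thom form and two theorems on closed manifolds}

Let $E$ be a Euclidean bundle with a metric connection, with curvature $R$ regarded as a form with values in $\Lambda^2E$. Let $v$ be the tautological section over $E$. The Thom form \cite{MQ}, \cite[Section 1.6]{BGV} is the Berezin integral
\begin{equation}\label{thom}
\U={\rm const}\int^B\exp\big(-\tfrac12|v|^2-i\nabla v-R\big),
\end{equation}
with values in the orientation line of $E$. It is closed, has fibre integral one, restricts to the Euler form on the zero section, and is multiplicative for direct sums.

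We use two known results. The first is \cite[Theorem 0.2]{BZ}: \emph{the formula of Theorem \ref{t1} holds when $X$ is a closed manifold.} Indeed, the integral of $\Phi^*\U$ over $t$ is the opposite of the Mathai--Quillen current used there. In \cite{BZ} the Milnor metric is defined by the Thom--Smale complex of a gradient field that satisfies Smale's condition. Filtering that complex by critical values gives our definition. By Stokes' theorem the integral is the same for any two gradient fields of one Morse function.

The second is Gilkey's theorem \cite[Section 2.4]{Gil}: \emph{a scalar local invariant of $k$-dimensional Riemannian manifolds that is polynomial of order $k$ in the derivatives of the metric, and vanishes on all products with a line, is a constant multiple of the Euler density.}

\section{Geometric setting and Laplace operator}\label{s3}

\subsection{Stratified pseudomanifolds}

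Spaces of depth zero are manifolds, and their isomorphisms are the diffeomorphisms. A space of depth at most $\dep$ is a metrizable space of pure dimension covered by Euclidean charts and by charts $V\times C(L)$. Here $V\subset\R^k$ is open, and $C(L)$ is an open cone over a compact space $L$ of positive dimension and of depth less than $\dep$. The points of the axis $V\times\{0\}$ have depth $1+{\rm depth}\,L$. Away from the points of depth $\dep$, the changes of chart are isomorphisms of spaces of smaller depth. Near such a point they have the form
\begin{equation}\label{trans}
(y,r,z)\mapsto(\phi(y),\,c(y)r,\,\gamma_y(z)),
\end{equation}
where $\phi$ is a diffeomorphism, $c>0$ is smooth, and $(y,z)\mapsto(y,\gamma_y(z))$ is an isomorphism. Isomorphisms in depth $\dep$ are defined by the same rule. Every Thom--Mather pseudomanifold has such an atlas, by Thom's first isotopy lemma; see \cite{Vero} and \cite[Section 2]{ALMP}.

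The axes fit together to form the singular strata. A function is \emph{controlled} if it is smooth on $X_{\rm reg}$ and, near each point of each axis, is a smooth function of $y$ alone. Controlled partitions of unity exist.

Replacing the cones by cylinders, repeatedly, turns each stratum $Y$ into the interior of a manifold with corners $\wt Y$. We write $\wt X$ for the one obtained from $X_{\rm reg}$. At a corner of codimension $j$ there are coordinates
\[
(y_1,r_1,\dots,y_j,r_j,y_{j+1}).
\]
We give \emph{level} $i-1$ to $r_i$ and to the components of $y_i$, and we put $s_i=r_1\cdots r_i$. For a coordinate $a$ we write $[a]$ for its level and $e_a=s_{[a]}^{-1}\partial_a$. By \eqref{trans}, the $e_a$ are local frames of a smooth bundle $E_Y$ over $\wt Y$, the \emph{wedge tangent bundle}. The ray spanned by $e_{r_i}$ over $r_i=0$ does not depend on the chart. Smooth sections of tensor powers of $E_Y^*$ are called wedge tensors.

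\subsection{Admissible metrics}

\begin{defi}
A symmetric wedge tensor on $\wt X$ is admissible if in every chart $V\times C(L)$ it has the form
\begin{equation}\label{adm}
g_Y(y)+a(y)dr^2+r^2b(y)+rq_1+r^2q_2 .
\end{equation}
Here $g_Y$ is a symmetric tensor on $V$, $a$ is a function on $V$, $b$ is a family of symmetric wedge tensors on $L$, $q_1$ and $q_2$ are wedge tensors, and $q_1$ has no components $dy^idy^j$. Admissible data $G=(g,h)$ consist of an admissible tensor that is positive definite on $\wt X$, and a metric on $F$ that is smooth on $\wt X$.
\end{defi}

The condition is invariant under \eqref{trans}, which mixes the $dy^i$ into the rest of the wedge coframe only with coefficients $O(r)$. Admissible tensors form a module over the controlled functions. So admissible data exist, can be patched, and form a convex set. The induced data on the link at $y$ are $g_{L,y}=b(y)/a(y)$ and $h|_{r=0}$. They are admissible, and they depend smoothly on $y\in\wt Y$ up to the boundary.

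\begin{lem}\label{LC}
The Levi-Civita connection of the metric induced on a stratum $Y$ extends smoothly to $E_Y$, and it depends smoothly on parameters.
\end{lem}

\begin{proof}
Put $g_{ab}=g(e_a,e_b)$. If $[c]<i\leq[a]$, then \eqref{adm} shows that $g_{ac}$ and all $\partial_ag_{bc}$ vanish at $r_i=0$. So these functions are divisible by $s_{[a]}/s_{[c]}$. Koszul's formula expresses $2g(\nabla_{\partial_c}e_a,e_b)$ as
\[
s_{[c]}\big(e_cg_{ab}+e_ag_{bc}-e_bg_{ac}+g([e_c,e_a],e_b)-g([e_c,e_b],e_a)-g([e_a,e_b],e_c)\big),
\]
and the first three terms are smooth. Up to order, the only nonzero brackets are $[e_{r_i},e_b]=-e_b/s_i$ for $[b]\geq i$. They contribute terms of two kinds. The first kind is $(s_{[c]}/s_i)g_{bc}$ with $[b]\geq i$ or $[c]\geq i$. The second is $g_{ab}/r_i$, where exactly one of $[a]$, $[b]$ is at least $i$. Both are smooth by the divisibility above.
\end{proof}

\subsection{The Laplace operator and the spectrum of a suspension}

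Any two admissible data on a compact $X$ are quasi-isometric, so they define the same complex $(\dom d,d)$. For a product with a closed manifold it is the tensor product of the complexes of the factors \cite{BL}. The forms that lie locally in $\dom d$ make up a complex of fine sheaves $\LL$. By the $L^2$ Poincar\'e lemma \cite{Che3,Bei}, its cohomology on $V\times C(L)$, with $V$ a ball, is given by \eqref{stalk}. That lemma uses only homotopies in $y$ and $r$, along which $F$ is constant, so it holds with our coefficients. Thus $\LL$ is the intersection complex of \cite{GM}.

For a locally closed set $S$ we write $\lambda_c(S)=\det H_c(S;\LL)$. Filtering by strata, and then by cohomological degree, gives
\begin{equation}\label{strata}
\lambda(X)\cong\bigotimes_Y\lambda_c(Y),\qquad \lambda_c(Y)\cong\bigotimes_q\big(\det H_c(Y;\HH^q_Y)\big)^{(-1)^q}.
\end{equation}
In the same way, $\lambda_c((0,\pi)\times L)\cong\lambda(L)^{-1}$ gives \eqref{poles}. Unless otherwise stated, $\Sigma L$ carries the admissible data $(dr^2+\sin^2r\,g_L,h)$.

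\begin{lem}\label{spec}
Suppose that the complex of $L$ is summable, and use the notation of Theorem \ref{t2}. Then the complex of $\Sigma L$ is summable, and it is the orthogonal sum of the following blocks.
\begin{enumerate}
\item Each element $\varphi$ of an orthonormal basis of harmonic $q$-forms gives a block in degrees $q,q+1$, with positive eigenvalues $j(j+p_q)$, $j\geq1$. Its kernel is spanned by $\varphi$ if $q$ is in the range \eqref{stalk}, and by $\sin^{2q-m}r\,dr\wedge\varphi$ otherwise.
\item Each $\nu_{q,i}$ gives an acyclic block in degrees $q,q+1,q+2$. Its eigenvalues are $(\mu_{q,i}^++j)(\mu_{q,i}^-+j+1)$ in degree $q$ and $(\mu_{q,i}^-+j)(\mu_{q,i}^++j+1)$ in degree $q+2$, for $j\geq0$. Both families occur in degree $q+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand in eigenforms of $L$. In the maximal case, $C_c^\infty(L_{\rm reg})$ is a core for $d_L^\dagger$, so a weak equation $d\omega=\omega'$ may be tested against $C_c^\infty(0,\pi)\otimes\dom d_L^\dagger$. Hence the complex is the sum of the maximal complexes of the blocks. In the minimal case apply this to the adjoint complex.

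A harmonic form gives the operator $f\mapsto f'$ in $L^2(\sin^{m-2q}r\,dr)$. If $m-2q\geq1$, logarithmic cutoffs show that $C_c^\infty$ is a core. The eigenfunctions are then Gegenbauer polynomials in $\cos r$, with eigenvalues $j(j+p_q)$, $j\geq0$. The case $m-2q\leq-1$ is adjoint to this one. For $m=2q$ we get the absolute or the relative de Rham complex of $[0,\pi]$.

A coexact eigenform $\varphi$ gives the block spanned by $\varphi$, $d\varphi$, $dr\wedge\varphi$ and $dr\wedge d\varphi$. In degree $q$ the quadratic form is
\[
\int_0^\pi\big(|f'|^2+\nu_{q,i}|f|^2\sin^{-2}r\big)\sin^{1-2\alpha_q}r\,dr .
\]
Because of the potential term, $C_c^\infty$ is a core. The functions $\sin^\kappa r$ times polynomials in $\cos r$, where $\kappa=\mu^+_{q,i}$, lie in the domain and are dense in $L^2$. The operator acts triangularly on them, with diagonal entries $(\kappa+j)(\kappa+j+1-2\alpha_q)$. In degree $q+2$ we find the same form with $-\alpha_q$ in place of $\alpha_q$. Finally, a closed form of degree $q+1$ in the block is $f\,d\varphi+f'dr\wedge\varphi=d(f\varphi)$, so the block is acyclic.
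\end{proof}

A relatively compact part of a chart $V\times C(L)$ can be placed, with its data, inside the compact space $\mathbb T^k\times\Sigma L$, which has the same depth as the chart. We refer to this as \emph{transplanting}. It can be done smoothly in parameters. For a Euclidean chart we use a torus.

\begin{lem}\label{local}
The complex of a compact space is summable. If two compact spaces with their data are isomorphic near the support of a bounded bundle endomorphism $B$, then the two traces $\Tr(B\e^{-t\Delta})$ differ by $O(t^\infty)$. In smooth families this holds with all parameter derivatives.
\end{lem}

\begin{proof}
By induction and Lemma \ref{spec}, the complex of $\mathbb T^k\times\Sigma L$ is summable for product data. By Lemma \ref{smooth} it is summable for all data. A controlled partition of unity and transplanting then show that the inclusion of $\dom(d+d^\dagger)$ into $L^2(X)$ belongs to a Schatten class.

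Lipschitz functions preserve the domain of $d+d^\dagger$, with commutator bounded by the Lipschitz constant. So the wave group has finite propagation speed. Write $\e^{-tx^2}=f_t(x)+f_t^\circ(x)$, where the Fourier transform of $f_t$ is supported in a small fixed interval and $f^\circ_t=O(t^\infty)$ in the Schwartz space. Then $f_t(d+d^\dagger)B$ is the same on both spaces, and $f_t^\circ(d+d^\dagger)$ is $O(t^\infty)$ in trace norm. The parameter derivatives of the difference are polynomially bounded by Lemma \ref{smooth}, and hence are $O(t^\infty)$ by interpolation.
\end{proof}

\section{The expansion of the heat trace}\label{s4}

On $\R^k\times C(L)$, with an infinite cone, put
\begin{equation}\label{resc}
S_{y_0,\ep}(y,r,z)=(y_0+\ep y,\ep r,z),\qquad G_{y_0,\ep}=(\ep^{-2}S_{y_0,\ep}^*g,\ S_{y_0,\ep}^*h).
\end{equation}
We rescale variations of $G$ in the same way, and endomorphisms by pullback. In wedge frames this simply composes the coefficients with $S_{y_0,\ep}$. Hence \emph{the rescaled objects are smooth up to $\ep=0$}, and $G_{y_0,\ep}$ stays admissible. We fix $\eta\in C_c^\infty(\R^k)$ with integral one, and a nonincreasing function $\kappa(r)$ of compact support that equals $1$ on $[0,1]$.

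\begin{prop}\label{heat}
Let $X$ be compact. Take smooth families of admissible data $G$ and of endomorphisms $B$ of the $F$-valued wedge forms, with $B$ smooth on $\wt X$ and of degree zero. Then $\Tr(B\e^{-t\Delta})$ is classical.
\end{prop}

\begin{proof}
We argue by induction on the largest depth of a point in the support of $B$. In depth zero, Lemma \ref{local} reduces the statement to the usual one on closed manifolds. In general we may assume that $G$ is defined on $\R^k\times C(L)$ and that $B$ has compact support in $\{r\leq1\}$.

Transplant $G_{y_0,\ep}$ from a neighbourhood of the support of $\eta\kappa$ to a fixed compact space, and let $\Delta_{y_0,\ep}$ be the resulting operator. By Lemma \ref{smooth},
\[
\phi(\ep,\tau)=\int_{\R^k}\Tr\big(\eta\kappa B_{y_0,\ep}\e^{-\tau\Delta_{y_0,\ep}}\big)dy_0
\]
is smooth for $0\leq\ep\leq1$ and $\tau>0$. Write $\equiv$ for equality up to $O(\tau^\infty)$ with all parameter derivatives. Since $\int\eta=1$, we have $\phi(1,\tau)\equiv\Tr(B\e^{-\tau\Delta})$.

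Let $\frac12\leq\sigma\leq1$ and $y_1=y_0+\ep v$, so that $S_{y_1,\sigma\ep}=S_{y_0,\ep}S_{v,\sigma}$. Lemma \ref{local} gives, uniformly down to $\ep=0$,
\[
\Tr\big(\eta(v+\sigma y)\,\eta\kappa B_{y_1,\sigma\ep}\e^{-\tau\sigma^{-2}\Delta_{y_1,\sigma\ep}}\big)\equiv
\Tr\big(\eta(y)\,\eta(\tfrac{y-v}{\sigma})\kappa(\tfrac r\sigma)B_{y_0,\ep}\e^{-\tau\Delta_{y_0,\ep}}\big).
\]
Integrating in $y_0$ and $v$, we obtain
\[
\sigma^{-k}\phi(\sigma\ep,\sigma^{-2}\tau)\equiv\int\Tr\big(\eta(y)\kappa(\tfrac r\sigma)B_{y_0,\ep}\e^{-\tau\Delta_{y_0,\ep}}\big)dy_0 .
\]
Differentiation at $\sigma=1$ gives
\[
\psi:=(\ep\partial_\ep-2\tau\partial_\tau-k)\phi\equiv-\int\Tr\big(\eta\,r\kappa'B_{y_0,\ep}\e^{-\tau\Delta_{y_0,\ep}}\big)dy_0 .
\]
The support of $\kappa'$ misses the axis. By induction, $\psi$ is therefore classical in $\tau$, with parameter $\ep\in[0,1]$. Integrating along the curve $\tau=t/\ep^2$ gives
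\begin{equation}\label{rg}
\phi(1,t)=t^{-k/2}\phi(\sqrt t,1)+\int_{\sqrt t}^1\ep^{-k}\psi(\ep,t/\ep^2)\frac{d\ep}{\ep}.
\end{equation}
The first term is classical by Taylor's theorem. The second is classical by the computation in the Appendix.
\end{proof}

Consequently \eqref{lim} defines a metric $\nm_X^{\rm RS}$ that depends smoothly on $G$. The link metrics are then defined, and they are smooth on $\wt Y$ up to the boundary. So is $\theta_Y$.

\section{The contribution of a stratum}\label{s5}

Fix a stratum $Y$. By \eqref{adm}, the inward normal to the face $r_i=0$ is a multiple of $e_{r_i}$. So in a corner chart
\[
\wh Y=\Big\{\big(x,\textstyle\sum_it_ie_{r_i}\big):\ t_i\geq0,\ t_ir_i=0\Big\}.
\]
This is a piecewise smooth manifold without boundary, it does not depend on $g$, and it inherits local orientations from $Y$.

A total boundary defining function $\rho$ is, in each corner chart, $r_1\cdots r_j$ times a positive smooth function. Hence $\xi=\nabla\rho$ is a smooth section of $E_Y$. At the centre of the chart, $d\rho(e_{r_i})$ is zero for $i<j$ and positive for $i=j$. So $\xi$ does not vanish on the boundary, $\rho$ can be chosen Morse, and
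\[
|v+t\xi|^2\geq|v|^2+t^2|\xi|^2\qquad\text{on }[0,\infty)\times\wh Y .
\]
It follows that the integral
\[
I_Y=\int_{[0,\infty)\times\wh Y}\Phi_Y^*(\theta_Y\wedge\U_Y)
\]
converges absolutely. Indeed, the integrand has Gaussian decay away from the critical points, and a neighbourhood of a critical point contributes $O(t^{-2})dt$. Also, as $t\to\infty$ the pullback of $\U_Y$ by $\Phi_Y(t,\cdot)$ tends to $\sum_x(-1)^{\ind x}\delta_x$, the sum being over the critical points.

For small $c$ the set $\{0<\rho\leq c\}$ is a product with $(0,c]$, and has no compactly supported cohomology. So the sublevel filtration gives $\lambda_c(Y)\cong\bigotimes_x\lambda_x^{(-1)^{\ind x}}$, and hence a metric $\nm^{\rm M}_Y$. We define
\[
\log\nm_Y^2=\log(\nm_Y^{\rm M})^2-I_Y .
\]
The definition makes sense for any smooth metric on $\lambda_Y$ over $\wt Y$.

Consider a path of such metrics and a path $g_u$ of admissible metrics. Let $\bar\theta_Y=d\log|\sigma|^2$ on $[0,1]\times\wt Y$. Let $\bar\U_Y$ be the Thom form of the metric connection $\nabla^{g_u}+du\,(\partial_u+\frac12g_u^{-1}\partial_ug_u)$.

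\begin{lem}\label{stratum}
The metric $\nm_Y$ does not depend on $\rho$, and
\begin{equation}\label{varY}
\log\nm_{Y,1}^2-\log\nm_{Y,0}^2=\int_{[0,1]\times\wh Y}\bar\theta_Y\wedge\bar\U_Y .
\end{equation}
\end{lem}

\begin{proof}
Fix $\rho$ and apply Stokes' theorem to the closed form $\Phi_Y^*(\bar\theta_Y\wedge\bar\U_Y)$ on $[0,1]\times[0,\infty)\times\wh Y$. The faces $u=0,1$ give the variation of $I_Y$. The limit $t\to\infty$ gives the variation of $\log(\nm^{\rm M}_Y)^2$. The face $t=0$ gives the right hand side of \eqref{varY}.

Next let $\rho$ and $\rho'$ be Morse and equal near the boundary. By \eqref{varY}, in comparing them we may suppose that the metric on $\lambda_Y$ comes from metrics on the bundles $\HH^q_Y$. Form the double of $\{\rho\geq c\}$ for small $c$, and extend the metrics from the first half. On the first half use either $\rho$ or $\rho'$, and on the second half use $2c-\rho$. Apply \cite{BZ} to each $\HH_Y^q$ with these two Morse functions, and subtract. The second half cancels, so $\rho$ and $\rho'$ give the same metric.

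Thus $\nm_Y$ depends only on the germ of $\rho$ at the boundary. Any two germs are joined by a path $\e^{uf}\rho$, with $f$ smooth on $\wt Y$. Since $\xi\neq0$ on the boundary, on short intervals of $u$ these germs have Morse representatives that do not depend on $u$ on a superlevel set containing all their critical points. The Stokes argument applies to this family. It gives zero, because $\bar\theta_Y\wedge\bar\U_Y$ now has no $du$ component.
\end{proof}

\section{Products, suspensions and gluing}\label{s6}

Using \eqref{strata}, put
\[
\A(X,G)=\log\left(\frac{\nm_X^{\rm RS}}{\bigotimes_Y\nm_Y}\right)^2 .
\]
The formula of Theorem \ref{t1} says that $\A=0$.

\subsection{Products and suspensions}

\begin{lem}\label{prod}
Let $M$ be a closed Riemannian manifold. Give $M\times X$ the product metric, and pull back $F$ and $h$ from $X$. Then $\A(M\times X)=\chi(M)\A(X)$.
\end{lem}

\begin{proof}
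Let $\chi(X)$ be the Euler characteristic of $H(X)$. By the McKean--Singer formula, the K\"unneth isomorphism $\lambda(M\times X)\cong\lambda(M)^{\chi(X)}\otimes\lambda(X)^{\chi(M)}$ preserves the Ray--Singer metrics. It also preserves the Milnor metrics if we use the functions $f\rho_Y$, where $f$ is a positive Morse function on $M$. On $\lambda(M)$ the two metrics agree, by the Cheeger--M\"uller theorem.

It remains to prove that $I_{M\times Y}=\chi(M)I_Y$. Multiplying the gradient by a positive function only reparametrizes $t$, so we may use the field $(\rho_Y\nabla\log f,\nabla\rho_Y)$. We have $\U_{M\times Y}=\U_M\wedge\U_Y$, and the pullback of $\theta_Y\wedge\U_Y$ is a form of top degree on $[0,\infty)\times\wh Y$. The pullback of $\U_M$ by any vector field has integral $\chi(M)$ over $M$. This gives the claim.
\end{proof}

\begin{lem}\label{susp}
$\A(\Sigma L)=-\A(L)$.
\end{lem}

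\begin{proof}
The strata of $\Sigma L$ are the poles and the products $Y=(0,\pi)\times Z$, where $Z$ is a stratum of $L$. By definition the poles contribute $\nm^{\rm RS}_{\Sigma L}\otimes\nm_L^{\rm RS}$. So we must show that $\nm_Y=\nm_Z^{-1}$. The link data along $Y$ are pulled back from $Z$, and so is $\theta_Y$. Take $\rho_Y=\rho_Z\sin r$. Its critical points are those of $\rho_Z$ at $r=\pi/2$, with the index raised by one. So the Milnor metrics are inverse to each other, and it remains to prove that $I_Y=-I_Z$.

Identify $\R e_0\oplus E_Z$ with $E_Y$ by $(a,w)\mapsto a\partial_r+w/\sin r$. The connection becomes $\nabla^Z+b\,\Theta$, where $b=\cos r$ and $\Theta$ is a one-form on $\wt Z$ with values in $e_0\wedge E_Z$. Regard $b$ as an independent variable. In \eqref{thom}, $da$ occurs only multiplied by $e_0$, and $db$ only multiplied by $\Theta$. Since $e_0\wedge e_0=0$, the form $\U_Y$ has no term containing $da\wedge db$. Hence
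\[
P=\int_{-\infty}^a\iota_{\partial_a}\U_Y\,da
\]
contains neither $da$ nor $db$, and $dP=\U_Y$. The limit of $P$ at $a=+\infty$ is closed, so it does not depend on $b$. Taking $b=0$ shows that this limit is $\U_Z$.

Now $\wh Y=J\times\wh Z$, where $J$ is the normal cycle of $(0,\pi)$. It is a line along which $a$ runs from $+\infty$ to $-\infty$. Since $\nabla\rho_Y=(\rho_Z\cos r,\nabla\rho_Z)$, the $E_Z$ component of $\Phi_Y$ is $\Phi_Z$. Thus $\Phi_Y^*(\theta_Z\wedge P)$ is a family of forms of top degree on $[0,\infty)\times\wh Z$, parametrized by $J$. Integrating its derivative along $J$ gives $I_Y=0-I_Z$.
\end{proof}

\subsection{Gluing along a singular hypersurface}

Let $X=X_+\cup_WX_-$, where the compact stratified space $W$ has a collar $(-1,1)\times W$, with coordinate $x$, on which the data are a product. Let $DX_\pm$ be the doubles. The decomposition $\lambda(X)\cong\lambda_c(X_+\setminus W)\otimes\lambda(W)\otimes\lambda_c(X_-\setminus W)$ and its analogues for the doubles give
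\begin{equation}\label{dbl}
\lambda(X)^{\otimes2}\cong\lambda(DX_+)\otimes\lambda(DX_-).
\end{equation}

\begin{prop}\label{glue}
$2\A(X)=\A(DX_+)+\A(DX_-)$.
\end{prop}

\begin{proof}
We show that \eqref{dbl} preserves both metrics. On the collar choose $\rho_Y=\e^{x^2}\rho_{Y\cap W}$, with $\rho_{Y\cap W}$ Morse. The integrals $I_Y$ then add up as required. A critical point in $W$ has the same index in $Y$ and in $Y\cap W$. So, on each step of the sublevel filtration, restriction to $W$ is the projection onto the critical points that lie in $W$. The Milnor metric is therefore the product of metrics on the three factors of $\lambda(X)$, each depending only on its own piece. This settles $\bigotimes\nm_Y$. We treat the Ray--Singer metric in three steps.

\emph{Step 1: the transmission complexes.} Let $C_+$ consist of the forms in $\dom d$ that vanish on $X_-$. Let $C_-$ consist of the restrictions of $\dom d$ to $X_-$. Let $\mathsf r$ be pullback by the reflection of the collar, and let $f(x)$ be a cutoff equal to $1$ near $0$. For $0\leq s\leq1$ let $C_s$ be the image of $C_+\oplus C_-$ under
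\[
(\omega_+,\omega_-)\mapsto(\omega_++sf\,\mathsf r\omega_-,\ \omega_-),
\]
with the $L^2$ inner product and the piecewise exterior derivative. Then $C_0=C_+\oplus C_-$, and $C_1$ is the complex of $X$. Equivalently, $C_s$ is $C_+\oplus C_-$ with differential $d+sS$, where $S\omega_-=df\wedge\mathsf r\omega_-$, and with an inner product $1+O(s)$. The exact sequence $0\to C_+\to C_s\to C_-\to0$ identifies all the determinant lines with that of $C_0$. Let $\nm_{t,s}$ be the metric \eqref{trunc} of $C_s$ on this line.

Fold the collar by $\mathsf r$. Near $W$, the complex $C_s$ becomes the orthogonal sum of the absolute complex of $[0,1)\times W$ in the direction $(s,1)\in\R^2$ and of the relative complex in the direction $(1,-s)$. These are tensor products of complexes on an interval with the complex of $W$. Hence the proof of Lemma \ref{local} applies to $C_s$, uniformly in $s$.

\emph{Step 2: variation for $s>0$.} Let $1_+$ be the characteristic function of $X_+$. Multiplication by $s$ on $X_+$ maps $C_1$ onto $C_s$, and acts on the determinant line by $s^{\chi(C_+)}$. By \eqref{var} and the McKean--Singer formula,
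\[
\partial_s\log\nm^2_{t,s}=\frac2s\big(\Str(1_+\e^{-t\Delta_s})-\Str(1_+\e^{-t\Delta_0})\big).
\]
Away from $W$ the two supertraces agree up to $O(t^\infty)$. Near $W$, the diagonal entries of $1_+$ on the absolute and relative summands are $s^2/(1+s^2)$ and $1/(1+s^2)$. The absolute and relative heat supertraces near $W$ differ by $\chi(W)+O(t^\infty)$, by the McKean--Singer formula on a cylinder. Therefore, uniformly in $s$,
\begin{equation}\label{ds}
\partial_s\log\nm^2_{t,s}=\frac{2s}{1+s^2}\chi(W)+\frac1sO(t^\infty).
\end{equation}

\emph{Step 3: small $s$.} Let $K$ and $\Pi$ refer to $C_0$, and put $Q=KS-\Pi SK$. From $dS+Sd=0$ we get $dQ-Qd=S-\Pi S\Pi$. So $1+sQ$ conjugates $d+sS$ into $d+s\Pi S\Pi$, and it induces the identity on $C_+$ and on the quotient $C_-$. The inner product is still $1+O(s)$. By Lemma \ref{smooth}, replacing it with that of $C_0$ changes $\log\nm_{t,s}^2$ by $O(st^{-c})$.

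After this replacement the complex is the orthogonal sum of the acyclic part of $C_0$ and the finite dimensional complex $(\ker\Delta_0,s\Pi S\Pi)$. For the latter we use $\int_t^\infty\e^{-\tau\nu}d\tau/\tau=-\log\nu-\ell+O(t\nu)$. The terms $\log\nu$ convert the $L^2$ metric on its cohomology into the $L^2$ metric on $\det\ker\Delta_0$. Thus, for an integer $n_0$,
\[
\log\nm^2_{t,s}=\log\nm^2_{t,0}+n_0\ell+O(st^{-c}).
\]
Take $s=t^{c+1}$ and integrate \eqref{ds} from there to $1$. We obtain
\[
\log\nm_{t,1}^2=\log\nm^2_{t,C_+}+\log\nm^2_{t,C_-}+\chi(W)\log2+n_0\ell+O(t).
\]

Apply this formula to $X$ with the two halves in either order, and to $DX_+$ and $DX_-$. In the difference corresponding to \eqref{dbl}, only a multiple of $\ell$ and $O(t)$ remain. Taking $\LIM$ completes the proof.
\end{proof}

\section{The proof of Theorem \ref{t1}: independence of the metric}\label{s7}

Let $\dot G$ be a variation of admissible data. It changes the $L^2$ inner product by an endomorphism $B$ to which Proposition \ref{heat} applies. Let $P_G(\dot G;\ell)$ be the order zero part of $\Str(B\e^{-t\Delta})$. We prove the following statement by induction on $\dep$.

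\medskip
\noindent$(\ast_\dep)$ \emph{For all compact spaces of depth at most $\dep$, the polynomial $P_G(\dot G;\ell)$ is constant in $\ell$, and $\A=0$.}
\medskip

This implies Theorem \ref{t1}. Indeed, the variation $\dot g=2g$ has $B=\dim X-2N$, and $\Str\e^{-t\Delta}$ is constant. So the order zero part of $\Str(N\e^{-t\Delta})$ is constant, and \eqref{lim} agrees with \eqref{defT}.

The statement $(\ast_0)$ follows from \cite{BZ}. From now on we assume $(\ast_{\dep-1})$. By Lemmas \ref{prod} and \ref{susp}, for every closed manifold $M$ and every $L$ of depth less than $\dep$,
\begin{equation}\label{model}
\A(M\times\Sigma L)=0
\end{equation}
for the product data. The aim of this section is the following result.

\begin{prop}\label{inv}
If $X$ has depth $\dep$, then $P_G(\dot G;\ell)$ is constant in $\ell$, and $\A(X,G)$ does not depend on $G$.
\end{prop}

\subsection{Localization on the deepest strata}

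Define
\[
\E_G(\dot G;\ell)=P_G(\dot G;\ell)-\sum_Y\int_{\wh Y}\iota_{\partial_u}(\bar\theta_Y\wedge\bar\U_Y),
\]
where the forms belong to a path with tangent $\dot G$. By \eqref{var} and \eqref{varY}, the variation of $\A$ is $\E_G(\dot G;0)$. The following properties hold by Lemmas \ref{LC} and \ref{local} and Proposition \ref{heat}.

\begin{enumerate}
\item[(a)] $\E$ is linear in $\dot G$, is invariant under isomorphisms, and depends only on the data near the support of $\dot G$. By transplanting, it is defined for compactly supported variations in a chart.
\item[(b)] $\E$ is smooth in smooth families, and it commutes with integration of $\dot G$ over a parameter.
\item[(c)] Multiplying $g$ and $\dot g$ by $\ep^{-2}$ replaces $\E_G(\dot G;\ell)$ with $\E_G(\dot G;\ell+2\log\ep)$. Indeed, $\Delta$ is multiplied by $\ep^2$, the link data and the connections are unchanged, and $\wh Y$ is invariant under dilation of the fibres.
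\item[(d)] $\E$ vanishes if the support of $\dot G$ contains no point of depth $\dep$. This follows from (a) and $(\ast_{\dep-1})$.
\end{enumerate}

Consider a chart $V\times C(L)$ of depth $\dep$, whose axis is open in a stratum $Y$ of dimension $k$. For $f\in C_c^\infty(V)$, let $\E_G(f\dot G;\ell)$ be the value of $\E$ on $f\dot G$ multiplied by a radial cutoff. By (d), it does not depend on the cutoff.

\begin{lem}\label{dens}
There is a smooth function $\mathsf a(G,\dot G)$ on $V$, independent of $\ell$, such that
\[
\E_G(f\dot G;\ell)=\int_Vf\,\mathsf a(G,\dot G)\,dy .
\]
The density $\mathsf a\,dy$ depends only on the germs of the data along the axis, is invariant under isomorphisms, and is smooth in smooth families. Moreover,
\begin{equation}\label{hom}
\mathsf a(G_{0,\ep},\dot G_{0,\ep})(0)=\ep^k\,\mathsf a(G,\dot G)(0).
\end{equation}
\end{lem}

\begin{proof}
Use the cutoff $\kappa(r/\ep)$ and the identity $\ep^k=\int\eta((y-y_0)/\ep)\,dy_0$. Properties (a)--(c) give
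\[
\ep^k\,\E_G(f\dot G;\ell+2\log\ep)=\int\E_{G_{y_0,\ep}}\big(\eta\kappa\,f(y_0+\ep y)\,\dot G_{y_0,\ep};\ell\big)\,dy_0 .
\]
The right hand side is smooth up to $\ep=0$, whereas $\ep^k\log^l\ep$ is not when $l>0$. So $\E_G(f\dot G;\ell)$ does not depend on $\ell$, and it equals the coefficient of $\ep^k$ on the right. Expanding $f$, we see that this coefficient is $\sum_{|\beta|\leq k}\int c_\beta\,\partial^\beta f\,dy_0$, with smooth functions $c_\beta$. Put $\mathsf a=\sum(-\partial)^\beta c_\beta$. Since $\E$ determines $\mathsf a$, the other statements follow from (a)--(c).
\end{proof}

Together with (d), this proves the first assertion of Proposition \ref{inv}.

\subsection{Variations that fix the metric of the stratum}

\begin{lem}\label{vert}
If $\dot g_Y=0$, then $\mathsf a(G,\dot G)=0$.
\end{lem}

\begin{proof}
Choose normal coordinates $y^1,\dots,y^k$ for $g_Y$ at the point considered. Rescale $r$ so that $a(0)=1$ in \eqref{adm}. Expand the wedge coefficients of $G$ and $\dot G$ in Taylor series in $(y,r)$, and split each term according to the factors $dy^i$ that it contains. Each resulting term is an admissible variation, since admissibility at the other faces is a linear condition on each coefficient separately.

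A term containing the monomial $y^\beta r^j$ has \emph{weight} $w=|\beta|+j$. Let $n_i$ be $\beta_i$ plus the number of its factors $dy^i$, and let $n=\sum_in_i$. The parts of weight zero are
\[
G_0=\big(|dy|^2+dr^2+r^2g_L,\ h_0\big),\qquad \dot G_0=\big(\dot a\,dr^2+r^2\dot b,\ \dot h_0\big).
\]
By \eqref{adm} and the hypothesis, the terms of $G-G_0$ and of $\dot G$ satisfy
\begin{equation}\label{count}
w\geq2\ \text{ and }\ n=w+2\quad\text{for the terms of $g_Y$},\qquad n\leq w\quad\text{for all the others}.
\end{equation}

Keep the finitely many terms of weight at most $k$, and multiply each of them, except $G_0$, by its own real variable. Then $\mathsf a(0)$ becomes a smooth function of these variables. By \eqref{hom} it is weighted homogeneous of weight $k$, and hence it is a polynomial. The discarded terms change $G_{0,\ep}$ and $\dot G_{0,\ep}$ by $O(\ep^{k+1})$. So, by \eqref{hom} again, $\mathsf a(G,\dot G)(0)$ is the value of this polynomial when all the variables equal one.

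We claim that every monomial of the polynomial has total $n_i\geq2$ for every $i$. Invariance under $y^i\mapsto-y^i$ shows that the total $n_i$ is even. Now set to zero all the variables with $n_i>0$. The data become a product with the line of $y^i$, the variation comes from the other factor, and $\mathsf a$ does not depend on $y^i$. Transplant the other factor to a compact space $X'$. By Lemma \ref{prod}, $\A(S^1\times X')=0$ for all data on $X'$, so $\mathsf a=0$. Hence no monomial has total $n_i=0$, and the claim follows.

Thus every monomial has total $n\geq2k$ and total weight $k$. By \eqref{count} each of its factors has $n\leq2w$, so each has $n=2w$. This holds only for $\dot G_0$ and for the quadratic terms of $g_Y$. For fixed $G_0$ and $\dot G_0$, the value $\mathsf a(0)$ is therefore a polynomial local invariant of $g_Y$ of order $k$, and it vanishes on products with a line. If $k$ is odd, it is zero. If $k$ is even, Gilkey's theorem gives
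\begin{equation}\label{euler}
\mathsf a(G,\dot G)\,dy=C(G_0,\dot G_0)\,e(TY)
\end{equation}
at the point considered, with $C$ linear in $\dot G_0$. This includes the case $k=0$, where $e=1$.

We compute $C$ on $S^k\times\Sigma L$. Write $\dot G_0$ as the sum of a variation of $(g_L,h_0)$ and a multiple of the Lie derivative of $G_0$ along $r\partial_r$. The first summand is the part of weight zero, at both poles, of the induced variation of the suspension. By \eqref{model}, (d) and \eqref{euler}, its constant satisfies $2\chi(S^k)C=0$. The second is the part of weight zero, at one pole, of the variation generated by a cutoff of $r\partial_r$. The flow of this field consists of isomorphisms, so it does not change $\A$, and $\chi(S^k)C=0$. Hence $C=0$.
\end{proof}

\subsection{Variations of the metric of the stratum}

Admissible data form a convex set. So by Lemma \ref{vert}, $\A(X,G)$ depends only on the metrics $g_Y$ of the strata of depth $\dep$, which are closed manifolds. It remains to show that this function has zero derivative.

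By linearity we may take $\dot g_Y$ supported in a small ball $V$. We are free to choose the rest of the data. Near $V$, let them be the product of $g_Y$ with a neighbourhood of a pole of $\Sigma L$, and let $\dot G$ be $\dot g_Y$ times a radial cutoff. Embed $V$ isometrically in a closed manifold $M$ of the same dimension. By (a) and (d), $2\E_G(\dot G;0)$ is the variation of $\A(M\times\Sigma L)$ under $\dot g_Y$. This is zero by \eqref{model}, and Proposition \ref{inv} is proved.

\section{The proof of Theorem \ref{t1}: conclusion}\label{s8}

Let $X$ have depth $\dep$. By Proposition \ref{inv} we may choose the data freely, so Proposition \ref{glue} applies to any collared decomposition.

Each stratum $Y$ of depth $\dep$ is compact. By \eqref{trans} it has a neighbourhood that is a bundle of cones, and a partition of unity on $Y$ gives a global radial function. Cut $X$ along level sets of these functions. The double of the outer part has depth less than $\dep$, so its invariant $\A$ vanishes. The double of the tube around $Y$ is a bundle $\mathcal S\to Y$ with fibre $\Sigma L$. It remains to prove that $\A(\mathcal S)=0$.

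Let $k=\dim Y$. For a smooth map $f:M\to Y$ from a closed $k$-manifold, put $\A(f)=\A(f^*\mathcal S)$, with the pulled back flat bundle. By the usual covering homotopy argument, homotopic maps give isomorphic spaces and flat bundles. So $\A(f)$ depends only on the homotopy class of $f$. By \eqref{model}, it vanishes when $f$ is null homotopic.

Suppose that a hypersurface separates $M$ into $M_+$ and $M_-$. After a homotopy, $f$ is constant across a collar, and Proposition \ref{glue} gives
\[
2\A(f)=\A(DM_+\to Y)+\A(DM_-\to Y).
\]
Consider a bordism over $Y$ with a single handle. Its two ends are $M_+\cup(S^{i-1}\times D^{k-i+1})$ and $M_+\cup(D^i\times S^{k-i})$. The doubles of the two second pieces map to $Y$ through the handle, so these maps are null homotopic. Hence $\A$ has the same value on the two ends.

Every bordism has a handle decomposition, so $\A(f)$ is an invariant of unoriented bordism over $Y$. The bordism $Y\times[0,1]$ now gives $2\A(\mathcal S)=0$. This proves $(\ast_\dep)$, and completes the proof of Theorem \ref{t1}. Corollary \ref{c1} follows from \eqref{varY}.

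\section{The proofs of Theorems \ref{t2} and \ref{t3}}

\subsection{The link metric}

Put $Z_p(s)=\sum_{j\geq1}(j(j+p))^{-s}$. By Lemma \ref{spec}, the torsion zeta function of $\Sigma L$ satisfies
\[
-2\,\mathsf t_{\Sigma L}(s)=\Xi_L(s)+\sum_q(-1)^qb_qZ_{p_q}(s).
\]
So $\Xi_L$ is regular at $0$ by Theorem \ref{t1}. By the Appendix, $Z_p'(0)=\log(p!/2\pi)$.

Next we compare the $L^2$ metrics in \eqref{poles}. For $q$ in the range \eqref{stalk}, the sequence of the poles is $0\to H^q(\Sigma L)\to H^q(L)^2\to H^q(L)\to0$, with the diagonal and the difference as maps. For the other $q$, it is the isomorphism $H^q(L)\cong H^{q+1}(\Sigma L)$ that is inverse to integration in $r$. Put $J_p=\int_0^\pi\sin^pr\,dr$. By Lemma \ref{spec}, passing from $L$ to $\Sigma L$ multiplies squared norms by $J_{p_q}$ in the first case. In the second case it multiplies them by $J_{p_q}^{-1}$ and raises the degree by one. Hence
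\[
\log|\cdot|_y^2=\log|\cdot|_{L^2(L)}^2+\frac12\sum_q(-1)^qb_q\log J_{p_q}-\log T(L)-\log T(\Sigma L).
\]
The duplication formula gives $p!\,J_p=2^p\,\Gamma(\frac{p+1}2)^2$, and Theorem \ref{t2} follows.

\subsection{The unimodular case}

If $\lambda_Y$ is given the flat metric $\mathsf m_Y$, then $\theta_Y=0$. So $\nm_Y$ is the Milnor metric of $\mathsf m_Y$, which equals the Reidemeister metric by \cite[Section 9]{Mil}. Apply \eqref{varY} to the path $\e^{uc_Y/2}\mathsf m_Y$, with $g$ fixed. The right hand side is $\int_{\wh Y}c_Y\U_Y$. Summing over $Y$ and using $\A=0$ proves Theorem \ref{t3}.

In the setting of Corollary \ref{c2}, the intersection complex of $F$ is obtained from that of $F_\Z$ by extension of scalars. The isomorphisms \eqref{strata}, and those given by the triangulations, are defined over $\Z$. So a generator of the determinant over $\Z$ of $IH(X;F_\Z)$ has norm one for $\nm_X^{\rm R}$. Its $L^2$ norm is $\prod_q(R_q/|IH^q(X;F_\Z)_{\rm tors}|)^{(-1)^q}$, and the corollary follows.

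\section*{Appendix}

We show that the integral in \eqref{rg} is classical. Given an integer $J>0$, expand $\psi$ in $\tau$, and then expand the remainder in $\ep$:
\[
\psi(\ep,\tau)=\sum_{j\leq J}\sum_l\psi_{jl}(\ep)\tau^{j/2}\log^l\tau+\sum_{i\leq J+k}\ep^i\psi_i(\tau)+O(\ep^{J+k+1}\tau^{J/2}).
\]
Here the $\psi_{jl}$ are smooth and the $\psi_i$ are classical. The error contributes $O(t^{J/2})$ to the integral. The other terms contribute
\[
t^{j/2}\int_{\sqrt t}^1\ep^{-k-j}\psi_{jl}(\ep)\log^l(t/\ep^2)\frac{d\ep}{\ep}
\qquad\text{and}\qquad
\frac12t^{(i-k)/2}\int_t^1\tau^{(k-i)/2}\psi_i(\tau)\frac{d\tau}{\tau}.
\]
Both are classical, by termwise integration, and the power of the logarithm rises by at most one. The same argument applies to the parameter derivatives.

Finally, we have
\[
Z_p(s)=\frac12\sum_{j\geq1}\big(j^{-2s}+(j+p)^{-2s}\big)-\frac12\sum_{j\geq1}\big(j^{-s}-(j+p)^{-s}\big)^2 .
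\]
The second sum is $O(s^2)$ at $s=0$. Lerch's formula for the Hurwitz zeta function then gives $Z_p'(0)=\log(p!/2\pi)$.

\end{document}
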